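\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\Sol}{\mathrm{Sol}_3}
\newcommand{\PSL}{\widetilde{\mathrm{PSL}}_2(\R)}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\arcosh}{arcosh}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lem}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\begin{document}
\title[Unduloids, handles and knots]{Unduloids, Handles and Knots: CMC Surfaces of Finite Topology in Homogeneous Three-Manifolds}
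\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $H>0$, $g\geq0$ and $k\geq2$ we construct a properly embedded surface in the Heisenberg space $\Nil$ with constant mean curvature $H$, genus $g$ and $k$ ends. For every $H>0$ we also find infinitely many pairwise non-isotopic surfaces of this kind with genus zero and sixteen ends. Hence the theorem of Korevaar, Kusner and Solomon on surfaces with two ends fails in $\Nil$, and so do the topological existence and uniqueness conjectures of Meeks. For large $H$ there are properly embedded twice punctured tori in $\Sol$ and $\PSL$ as well. The same construction yields unduloids about every half-turn axis of every metric Lie group diffeomorphic to $\R^3$, for every supercritical mean curvature.
\end{abstract}
\maketitle

\section*{Introduction}
Properly embedded surfaces of finite topology and constant mean curvature $H>0$ in $\R^3$ are subject to strong restrictions. Such an $H$-surface cannot have exactly one end \cite{Mee88}. If it has two ends, it is a Delaunay surface by the theorem of Korevaar, Kusner and Solomon \cite{KKS}, and so it has genus zero. The same holds in $\mathbb H^3$ for $H>1$ \cite{KKMS}. In $\mathbb H^2\times\R$, the examples contained in a vertical cylinder are rotational \cite{Maz}.

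Now let $X$ be any three-dimensional metric Lie group diffeomorphic to $\R^3$. It contains $H$-spheres exactly when $H$ exceeds a critical value $H(X)$ \cite{MMPR}. Among the open problems in \cite{MP} are two conjectures of Meeks for this range of $H$. The \emph{topological existence conjecture} describes the topological types of properly embedded $H$-surfaces in $X$. In particular, it predicts that every finite type with at least three ends occurs, and that finite positive genus with two ends never does. The \emph{topological uniqueness conjecture} predicts that diffeomorphic complete embedded $H$-surfaces of finite topology are ambiently isotopic.

In $\Nil$, $\PSL$ and $\Sol$ there have been few examples on which to test these statements. The non-compact ones known to us are invariant under a one-parameter group, like the surfaces of \cite{Tom,FMP,KT} and the cylinders of Vr\v zina \cite{Vrz}. Horizontal unduloids exist in $\mathbb H^2\times\R$ \cite{MT14,MT20}, and Vr\v zina asked whether they exist in the three spaces above \cite[Section 7.3]{Vrz}.

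In the first part of this paper we join tangent $H$-spheres in an arbitrary $X$ by small necks, with estimates that do not depend on the number of spheres. This answers Vr\v zina's question: by Theorem~\ref{thm:und}, unduloids exist about every half-turn axis, for every $H>H(X)$.

The second part contains the main results. By Theorem~\ref{thm:top}, \emph{every finite topological type with at least two ends is realised by a properly embedded $H$-surface in $\Nil$, for every $H>0$}. The examples with two ends have arbitrary genus and lie in a vertical cylinder. By Theorem~\ref{thm:knot}, \emph{a single finite type is realised in infinitely many isotopy classes}. Thus in $\Nil$ all the non-compact finite types predicted by Meeks occur, but both conjectures are false. Theorem~\ref{thm:sol} gives embedded examples of genus one with two ends in $\Sol$ and $\PSL$, for large $H$.

The analysis follows the gluing method of Kapouleas \cite{Kap,BK}, in particular his use of balancing and of small mismatches that cancel the cokernel. Green's functions are used as in \cite{MPP}. Chains and networks of small spheres in Riemannian manifolds were treated in \cite{BM,But}, where the gradient of the scalar curvature supplies a force, and gluing is suggested in \cite{MP} as an approach to existence. We add two ingredients. First, long chains of spheres in $\Nil$ look from far away like sub-Riemannian geodesics, whatever the value of $H$. Balanced nets of such geodesics can contain bigons and can be knotted. Second, the ends are controlled by conservation laws alone, so that we need no model surfaces for them.

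\part{Gluing spheres in metric Lie groups}
Section~1 collects facts on spheres and flux. Section~2 reduces the gluing problem to finitely many equations. In Section~3 we solve them for a periodic chain.

\section{Preliminaries on metric Lie groups}
Throughout, $X$ is a metric Lie group diffeomorphic to $\R^3$, with identity $1$ and Lie algebra $\g$, and $H>H(X)$. Tangent vectors are identified with elements of $\g$ by left translation. We write $N$ for the outer unit normal of a surface and compute mean curvature with respect to $-N$. The Jacobi operator is $L=\Delta+|A|^2+\mathrm{Ric}(N)$.

\subsection{Constant mean curvature spheres}
We quote the following from \cite[Theorems 1.1, 1.2 and Proposition 3.4]{MMPR}.
\begin{enumerate}[(S1)]
\item There is an $H$-sphere $S$, unique up to left translation. It bounds a unique mean convex immersed ball. We may place $S$ so that it is invariant under all isometries fixing $1$.
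\item The left invariant Gauss map $N\colon S\to\mathbb S^2\subset\g$ is a diffeomorphism.
\item $S$ has nullity three. Hence $\ker L$ consists of the functions $\varphi_K=\langle K,N\rangle$ with $K$ right invariant.
\item For large $H$ the sphere bounds a small isoperimetric region. Hence it converges smoothly to a round sphere after rescaling, as $H\to\infty$ (see \cite{MJ}).
\end{enumerate}
For $F\in\g\setminus\{0\}$ let $P(F)\in X$ be the point of $S$ with normal $F/|F|$, and put
\[
T(F)=P(F)P(-F)^{-1}.
\]
The sphere $T(F)S$ touches $S$ at $P(F)$ with opposite normal. We call the contact \emph{strict} if, near this point, $T(F)S$ lies outside $S$ at distance at least $cr^2$, where $r$ is the distance to $P(F)$ and $c>0$.

We regard $F$ as a force acting at $P(F)$. Its \emph{momentum} is the functional
\[
\mu_F(K)=\langle K(P(F)),F\rangle
\]
on Killing fields. We identify functionals on right invariant fields with vectors in $\g$, by evaluating the fields at $1$. The restriction of $\mu_F$ then becomes a vector $p(F)$. A \emph{chain} is a sequence of spheres $c_iS$ and forces $F_i$ with
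\begin{equation}\label{chain}
c_{i+1}=c_iT(F_i),\qquad p(-F_i)+p(F_{i+1})=0.
\end{equation}

\subsection{Flux}
For a Killing field $K$ choose a one-form $\omega_K$ with $d\omega_K=\iota_K\mathrm{vol}$. If $\gamma$ is a boundary curve of a compact oriented immersed surface $\Sigma$, with outer conormal $\eta$, put $\Flux(\gamma,K)=\int_\gamma(\langle K,\eta\rangle\,ds+2H\omega_K)$. The divergence theorem gives
\begin{equation}\label{flux}
\sum_{\gamma\subset\partial\Sigma}\Flux(\gamma,K)=-2\int_\Sigma(H_\Sigma-H)\langle K,N\rangle .
\end{equation}

\section{Joining spheres by necks}
Take a finite oriented graph; loops are allowed. Each edge $e$ consists of a half-edge $e^-$ at its tail and a half-edge $e^+$ at its head. Fix $\Lambda>1$ and let $\eps>0$ be small. The \emph{data} are vectors $F_e,\sigma_e\in\g$ with
\[
\Lambda^{-1}\leq|F_e|\leq\Lambda,\qquad|\sigma_e|\leq\eps^{1/4}.
\]
We put $F_{e^-}=F_e$ and $F_{e^+}=-F_e+\sigma_e$. We require the vectors $F_h$ of the half-edges $h$ at any one vertex to make angles of at least $\Lambda^{-1}$ with each other.

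We shall build a closed surface from immersed pieces $\Sigma_v\to X$, one for each vertex. For each edge $e$ from $v$ to $v'$ there will be $T_e\in X$ such that $\Sigma_v$ and $T_e\Sigma_{v'}$ join smoothly along a boundary curve. If points $c_v\in X$ satisfy $c_{v'}=c_vT_e$ for all edges, then $\bigcup c_v\Sigma_v$ is an immersed surface in $X$. The metric and the mean curvature make sense even if no such points exist.

\begin{Prop}\label{prop:glue}
For $\eps<\eps_0$ there are pieces $\Sigma_v$ and elements $T_e$, depending continuously on the data, with the following properties. The number $\eps_0$ and all estimates depend on $X$, $H$ and $\Lambda$, but not on the graph.
\begin{enumerate}[(a)]
\item \emph{[Shape]:} $T_e=T(F_e)\exp O(\eps^{1/4})$. As $\eps\to0$, each $\Sigma_v$ converges to $S$ in Hausdorff distance, and smoothly away from the points $P(F_h)$. The neck of $e$, enlarged by $1/\eps$, converges to a catenoid with waist radius $|F_e|$.
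\item \emph{[Flux]:} There are curves $\gamma_h\subset\Sigma_v$, one for each half-edge $h$ at $v$, which cut the surface into spherical parts and neck parts. With the conormal pointing towards the neck,
\[
\Phi_h:=(2\pi\eps)^{-1}\Flux(\gamma_h,\cdot)=\mu_{F_h}+O(\eps^{3/10}).
\]
\item \emph{[Equations]:} There are vectors $b_e=\sigma_e+O(\eps^{3/10})$ such that the neck part of $e$ has mean curvature $H$ if $b_e=0$. The spherical part of $v$ has mean curvature $H$ if $\sum_{h\text{ at }v}\Phi_h$ vanishes on right invariant fields.
\item \emph{[Embedded necks]:} Suppose that $b_e=0$ and that the contact at $P(F_e)$ is strict. Then the neck and the two adjacent discs of a fixed radius form an embedded annulus. Here the radius and $\eps_0$ also depend on the constant $c$ of the contact.
\item \emph{[Symmetry]:} The construction commutes with isometric automorphisms of $X$ and with automorphisms of the oriented graph.
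\end{enumerate}
\end{Prop}

The proof takes up the rest of this section. We put $\lambda=|\log\eps|$. Estimates near a contact point are understood to hold for derivatives too, with the loss of one factor $r$ for each derivative.

\subsection{The approximate solution}
\emph{Spheres.} For a vertex $v$, let $\chi_v\geq0$ be a cut-off function on $S$ which vanishes on small discs of fixed radius about the points $P(F_h)$ and equals $1$ outside the discs of twice that radius. Put $\W_v=\{\chi_v\varphi_K: K\text{ right invariant}\}$. The $L^2$ pairing of $\W_v$ with $\ker L$ is non-degenerate. With $a_h=\eps|F_h|$, there is therefore a unique $U_v\perp\W_v$ with
\[
LU_v+2\pi\sum_{h\text{ at }v}a_h\delta_{P(F_h)}\in\W_v .
\]
Use the chart $y\mapsto P(F_h)\exp y$. Let $t$ be the component of $y$ along $F_h$ and let $r$ be its distance from $\R F_h$. Then $U_v=-a_h\log r+\beta_h+O(\eps r)$ with a constant $\beta_h=O(\eps)$. Where $r$ is comparable to $\eps^{2/3}$, the normal graph of $U_v$ over $S$ is thus given by $t=-a_h\log r+\beta_h+O(\eps^{4/3})$. Put
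\[
x_h=P(F_h)\exp\Big(\big(\beta_h-a_h\log\tfrac{a_h}2\big)\tfrac{F_h}{|F_h|}\Big),\qquad T_e=x_{e^-}x_{e^+}^{-1}.
\]
The point $x_h$ is $O(\eps\lambda)$ away from $P(F_h)$. In the chart $y\mapsto x_h\exp y$ the same part of the graph is
\begin{equation}\label{match}
t=-a_h\log(2r/a_h)+O(\eps^{4/3})=-a_h\arcosh(r/a_h)+O(\eps^{4/3}).
\end{equation}
The translation $T_e$ identifies the charts of $e^+$ and $e^-$.

\emph{Necks.} Let $\Cat(F)\subset\g$ be the half-catenoid $t=-|F|\arcosh(r/|F|)$ with axis $F$. Then $\Cat(F)\cup\Cat(-F)$ is a catenoid. On the annulus $2|F|\leq r\leq3|F|$ of its second half, pass from $\Cat(-F)$ to $\Cat(-F+\sigma)$ by a fixed cut-off function. This gives an annulus $\mathcal C(F,\sigma)$. Twice its Euclidean mean curvature is $W_F(\sigma)+O(|\sigma|^2)$, where $W_F$ is linear in $\sigma$ and both terms are supported in the transition annulus. The fluxes of the two ends of $\mathcal C(F,\sigma)$ add up to $-2\pi\sigma$. So the Euclidean version of \eqref{flux}, differentiated at $\sigma=0$, gives
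\begin{equation}\label{pair}
\int W_F(\sigma)\,N=2\pi\sigma .
\end{equation}
Place $\eps\,\mathcal C(F_e,\sigma_e)$ in the common chart of $e^\pm$. Join it to the two graphs by a cut-off function on $\eps^{2/3}\leq r\leq2\eps^{2/3}$, using \eqref{match}. Doing this for all edges gives a closed surface $M$. Let $\W_e$ be the space of the functions $W_{F_e}(b)$, $b\in\g$, transplanted to the neck of $e$. Let $\W$ be the sum of all $\W_v$ and $\W_e$.

\emph{The error.} Let $\rho$ be a smooth positive function on $M$, comparable to $|y|$ near each neck and to $1$ elsewhere. The induced metric divided by $\rho^2$ has uniformly bounded geometry. We denote its H\"older norms by $\|\cdot\|_{k,\alpha}$. Then
\begin{equation}\label{error}
2H_M-2H=w_0+E,\qquad w_0\in\W,\qquad\|\rho^2E\|_{0,\alpha}\leq C\eps^{4/3},
\end{equation}
and the $\W_e$-component of $w_0$ is $\eps^{-1}W_{F_e}(\sigma_e)$. Indeed, for $r\leq2\eps^{2/3}$ the mean curvature differs from the Euclidean one by $O(1)$, and $\rho^2\leq C\eps^{4/3}$. The cut-off in \eqref{match} contributes $O(\eps^{4/3})$ to $\rho^2E$, and the terms quadratic in $\sigma_e$ contribute $O(\eps^{3/2})$. Elsewhere $E$ consists of the nonlinear terms in $U_v$, which contribute $O(\eps^2/\rho+\eps^2\lambda^2)$.

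\subsection{The linear problem}
\begin{Lem}\label{lem:lin}
For $f\in C^{0,\alpha}(M)$ there are unique $u\perp\W$ and $w\in\W$ with $Lu=f+w$. They satisfy $\|u\|_{2,\alpha}+\|\rho^2w\|_{0,\alpha}\leq C\lambda^2\|\rho^2f\|_{0,\alpha}$.
\end{Lem}
\begin{proof}
The problem has Fredholm index zero, so it suffices to prove the estimate. If it fails, the Schauder estimates give a sequence of graphs, data and solutions with
\[
\eps\to0,\qquad\sup|u|+\sup|\rho^2w|=1,\qquad\lambda^2\|\rho^2f\|_{0,\alpha}\to0 .
\]
Choose any vertex in each graph. A subsequence converges to a bounded solution of $Lu=w$ on $S$ minus finitely many points, and the singularities are removable. Pairing with $\ker L$ gives $w=0$. Then $u\in\ker L$, and orthogonality gives $u=0$.

Next choose any edge in each graph and enlarge its neck by $1/\eps$. A subsequence converges to a bounded solution of $Lu=W_F(b)$ on a catenoid. The Gauss map turns the Jacobi operator into a multiple of $\Delta+2$ on the twice punctured round sphere, and again the singularities are removable. The kernel consists of the components of $N$. By \eqref{pair} we get first $b=0$ and then $u=0$.

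Hence $\rho^2w\to0$ uniformly. Also, for each fixed $R$, we have $u\to0$ uniformly outside the annuli $R\eps\leq r\leq1/R$ of the half-edges. On such an annulus put $s=\log r$ and $\omega=r^{1/2}+(\eps/r)^{1/2}$. In polar coordinates, $r^2\Delta$ differs from $\partial_s^2+\partial_\vartheta^2$ by an operator with coefficients $O(\omega^2)$, and the potential of $r^2L$ is $O(\omega^2)$. For large $R$ the function $B=\omega+s^2/\lambda^2$ therefore satisfies
\[
0\leq B\leq2,\qquad r^2\Delta B\geq\omega/8+\lambda^{-2}.
\]
Since $w=0$ and $\omega\leq2R^{-1/2}$ on the annulus,
\[
|r^2\Delta u|\leq C\omega^2+o(\lambda^{-2})\leq CR^{-1/2}\,r^2\Delta B .
\]
The maximum principle gives $|u|\leq o(1)+CR^{-1/2}$. For large $R$ this contradicts the normalisation.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:glue}}
Twice the mean curvature of the normal graph of $u$ over $M$ is $2H_M-Lu+Q(u)$. Since $\rho\geq\eps/C$, scaling gives
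\[
\|\rho^2(Q(u)-Q(u'))\|_{0,\alpha}\leq C\eps^{-1}(\|u\|_{2,\alpha}+\|u'\|_{2,\alpha})\|u-u'\|_{2,\alpha}
\]
when $u$ and $u'$ are small compared with $\eps$. By \eqref{error}, Lemma~\ref{lem:lin} and the contraction principle, the equation $Lu=E+Q(u)+w$ has a unique solution $u\perp\W$, $w\in\W$ with
\[
\|u\|_{2,\alpha}+\|\rho^2w\|_{0,\alpha}\leq C\lambda^2\eps^{4/3}\leq\eps^{13/10}.
\]
The graph of $u$, cut along the waists, gives the pieces $\Sigma_v$. Its mean curvature is $H+(w_0-w)/2$. We define $b_e$ by writing the $\W_e$-component of $w_0-w$ as $\eps^{-1}W_{F_e}(b_e)$. This proves (a) and the first half of (c). The second half follows from \eqref{flux}, because the pairing of $\W_v$ with the functions $\langle K,N\rangle$ remains non-degenerate on $\Sigma_v$. Continuity and (e) follow from uniqueness, since all cut-off functions can be chosen to depend on distances only.

For (b), let $\gamma_h$ be the curve lying over the circle $r=\eps^{1/3}$ of $S$. There the surface is the normal graph over $S$ of $V=U_v+\tilde u$, where $|\tilde u|+r|\nabla\tilde u|\leq C\eps^{13/10}$. The flux is the integral of a smooth function of $(V,\nabla V)$. By \eqref{flux}, applied to a graph over the enclosed disc, it vanishes for $V=0$ and has linear part
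\[
\int(\varphi_K\,\partial_\eta V-V\,\partial_\eta\varphi_K).
\]
Let $K$ be a Killing field of norm one, for some fixed norm. The nonlinear terms are $O(r\cdot(\eps/r)^2)=O(\eps^{5/3})$. By Green's formula, $U_v$ contributes exactly $2\pi\eps\mu_{F_h}(K)$ to the linear part. The contribution of $\tilde u$ is at most $C\eps^{13/10}(|\mu_{F_h}(K)|+r)$. Thus
\begin{equation}\label{fine}
\Phi_h(K)=\big(1+O(\eps^{3/10})\big)\mu_{F_h}(K)+O(\eps^{3/5}),
\end{equation}
which implies (b).

For (d), note that $b_e=0$ makes the fluxes through $\gamma_{e^-}$ and $T_e\gamma_{e^+}$ opposite. The two points at which the forces act are $O(\eps\lambda)$ apart. Apply \eqref{fine} to the right invariant fields with $\mu_{F_e}(K)=0$. It shows that the angle between $F_{e^-}$ and $-F_{e^+}$ is $O(\eps^{3/5})$. For $r\leq R\eps$ the neck is close to a catenoid. For $R\eps\leq r\leq r_0$, with $r_0$ small and fixed, it consists of two graphs over $F_e^\perp$. If $r\leq2\eps^{2/3}$, their heights differ by $(2+o(1))a\arcosh(r/a)>0$, where $a=\eps|F_e|$. For larger $r$ they differ by at least
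\[
\tfrac c2r^2-C\eps^{3/5}r+a\log(2r/a)-C\eps\ \geq\ -C\eps^{6/5}+\eps\lambda/C-C\eps\ >\ 0 .
\]
So the two graphs are disjoint. \qed

\section{Unduloids}
By an \emph{axis} we mean a one-parameter subgroup $\Gamma(s)=\exp(sE)$, $|E|=1$, which is the fixed point set of an isometric automorphism of order two. This automorphism is the \emph{half-turn} about $\Gamma$. Every $X$ has an axis \cite[Proposition 3.6]{MMPR}. As in \cite{Vrz}, an \emph{unduloid} with axis $\Gamma$ is an Alexandrov embedded $H$-annulus which is periodic under a discrete group of left translations along $\Gamma$.

\begin{Theorem}\label{thm:und}
Let $X$ be a metric Lie group diffeomorphic to $\R^3$, let $\Gamma$ be an axis, and let $H>H(X)$. For every small $\eps>0$ there is an unduloid with axis $\Gamma$, mean curvature $H$ and flux $2\pi\eps$ along $\Gamma$. It is invariant under the half-turn, and it converges to a chain of tangent $H$-spheres as $\eps\to0$. It is properly embedded in each of the following cases:
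\begin{enumerate}[(a)]
\item $X=\R^2\rtimes_A\R$, the axis is the base $\{0\}\times\R$, and $S$ is embedded;
\item $H$ is sufficiently large.
\end{enumerate}
\end{Theorem}

For all $H>H(X)$, case (a) covers the base of $\Sol$ by \cite{DM,Mee13}, and the horizontal geodesics of $\Nil$ and $\PSL$ by \cite[Section 4]{Vrz}. The two diagonal geodesics of $\Sol$ considered in \cite{Vrz} are axes as well.

\begin{proof}
By (S1) the half-turn lifts to an isometric involution of the ball bounded by $S$. By (S2) its fixed points on the boundary are those with normal $\pm E$. They are joined by a geodesic arc of fixed points, of length $\ell>0$ say, which is mapped into $\Gamma$. Hence $P(\pm E)\in\Gamma$ and $T(E)=\Gamma(\ell)$.

Apply Proposition~\ref{prop:glue} to the graph with one vertex and one loop $e$. Take $F_e=tE$ and $\sigma_e=sE$, where $t\in[\frac12,2]$ and $|s|\leq\eps^{1/4}$. By symmetry $T_e\in\Gamma$ and $b_e\in\R E$. Let $K$ be the right invariant field with $K(1)=E$, so that $\mu_{F_e}(K)=t$. The map
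\[
(t,s)\mapsto\big(1+t-\Phi_{e^-}(K),\ s-\langle b_e,E\rangle\big)
\]
sends the parameter rectangle into itself. At a fixed point, $b_e=0$ and $\Phi_{e^-}(K)=1$. As $T_e$ preserves $K$, formula \eqref{flux} on the neck gives $(\Phi_{e^-}+\Phi_{e^+})(K)=0$. By symmetry, $\Phi_{e^-}+\Phi_{e^+}$ also vanishes on the right invariant fields generated by $E^\perp$. So $\bigcup_{i\in\mathbb Z}T_e^i\Sigma_v$ is an $H$-annulus. It bounds the immersed solid cylinder obtained by joining the deformed balls through the necks.

In case (a), the coordinate $z$ has left invariant gradient $E$. By (S2), its only critical points on $S$ are $P(\pm E)$, and they are non-degenerate. Thus the spheres of the chain lie in consecutive slabs, and they meet only in strict contacts. In case (b) they meet only in strict contacts by (S4), since $\Gamma$ is a properly embedded line. In both cases, embeddedness follows from Proposition~\ref{prop:glue} (a) and (d).
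\end{proof}

\part{Handles and knots}
In Sections~4 and~5 we turn balanced nets of horizontal curves in $\Nil$ into $H$-surfaces. Sections~6 and~7 provide the nets for the two main theorems. Section~8 deals with $\Sol$ and $\PSL$.

\section{Preliminaries on \texorpdfstring{$\Nil$}{Nil}}
\subsection{Model and conserved quantities}
Up to scaling, $\Nil$ is $\C\times\R$ with product and metric
\[
(w,z)(w',z')=(w+w',z+z'+\im(\bar ww')),\qquad|dw|^2+\theta^2,\quad\theta=dz-\im(\bar w\,dw).
\]
Here $H(\Nil)=0$. We write vectors as $F=(f,j)$ with $f=dw(F)$ and $j=\theta(F)$. Left translations are affine maps, and the dilations $D_n(w,z)=(w/n,z/n^2)$ are automorphisms.

The Killing fields are spanned by the right invariant fields $K_1,K_2,K_3$ extending the standard basis, together with the generator $K_0$ of the rotations of $w$. For a functional $\Phi$ on this space put
\[
\Pi=\Phi(K_1)+i\Phi(K_2),\qquad J=\Phi(K_3),\qquad I=|\Pi|^2+J^2+4J\Phi(K_0).
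\]
If $\Phi(K)=\langle K(w,z),F\rangle$, then $\Phi(K_0)=\im(\bar wf)-j|w|^2$ and
\begin{equation}\label{inv}
J=j,\qquad\Pi=f-2ijw,\qquad I=|F|^2 .
\end{equation}
So if we move the origin to $(w_0,z_0)$ by a left translation, then $J$ and $I$ are unchanged and $\Pi$ becomes $\Pi+2iJw_0$. These rules hold for every $\Phi$, because they are polynomial identities and the special functionals form a set with interior points.

\subsection{Spheres and chains}
The $H$-sphere is rotational \cite{Tom,FMP}. It is a bigraph over the disc $r=|w|\leq1/H$, and its upper half has slope $-Hr\sqrt{(1+r^2)/(1-H^2r^2)}$. Hence it has positive Euclidean Gauss curvature, and so have its left translates. In particular, $S$ and $T(F)S$ meet only at $P(F)$, and all contacts are uniformly strict.

For a unit vector $F=(f,j)$ put $\alpha=\arctan(j/H)$. The profile gives
\[
P(F)=\Big(\frac f{H+ij},\ \frac{1+H^2}{2H^2}(\alpha+\sin\alpha\cos\alpha)\Big).
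\]
With \eqref{inv} it follows that
\begin{equation}\label{step}
T(F)=\Big(\frac{2Hf}{H^2+j^2},\ \zeta(j)\Big),\qquad p(F)=(e^{-2i\alpha}f,\ j),
\end{equation}
where $\zeta$ is smooth and odd. Thus $p$ is a norm preserving diffeomorphism of $\g\setminus\{0\}$. Along a chain, $j$ is constant and $f$ turns by $4\alpha$ at each step.

\subsection{Strings and nets}
A \emph{string} is a curve $(w,z)$ together with a force $(f,j)$, $f\neq0$, such that
\begin{equation}\label{string}
w'=f/|f|,\qquad z'=\im(\bar ww'),\qquad f'=2ijw',\qquad j'=0 .
\end{equation}
These curves are the sub-Riemannian geodesics. Reversing the orientation changes the sign of the force. If $j=0$, the string is \emph{straight}. Otherwise it is \emph{helical} and projects to a circle of radius $|f|/(2|j|)$. If we move the origin to a point over the centre of this circle, then $z'$ is a constant with the sign of $j$. If we move it to a point over the circle itself, then $z$ is still strictly monotone, because $z'=j|w|^2/|f|$.

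\begin{Lem}\label{lem:limit}
Consider the chain with $c_0=1$, initial force $(f,j/n)$ and $\lfloor nH\ell/2\rfloor$ steps. Apply $D_n$ to its centres and multiply the vertical components of its forces by $n$. As $n\to\infty$, the result converges to the string of length $\ell$ with initial force $(f,j)$. The convergence is locally $C^1$ in $(f,j)$.
\end{Lem}
\begin{proof}
Put $h=2/(nH)$. By \eqref{step}, each rescaled step is right multiplication by $(hf/|f|+O(h^3),O(h^3))$, and $f$ turns by $2jh/|f|+O(h^3)$. The errors are smooth in $(f,j)$. So the recursion is a consistent one-step scheme for \eqref{string} with step size $h$.
\end{proof}

\begin{Def}
A \emph{net} is a connected, properly embedded graph with finitely many nodes and edges, whose edges are strings, and in which the outgoing forces at each node add up to zero. Its unbounded edges are called \emph{ends}. A net is \emph{admissible} if the following hold.
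\begin{enumerate}[(N1)]
\item Any two edges at a node make an angle greater than $\pi/3$.
\item The straight ends project to rays with distinct directions. Helical ends which both rise, or both descend, project to circles bounding disjoint closed discs.
\item The graph arises from a rooted tree by doubling some bounded edges. The nodes of the resulting \emph{bigons} have degree three and are not the root. With all edges oriented away from the root, each node has an outgoing edge which is not a straight end.
\item Each bigon is non-degenerate in the following sense. Fix its first node, the lengths of its two sides, and the sum of their initial forces. Then the difference of their endpoints has invertible derivative with respect to the initial force of the first side.
\end{enumerate}
\end{Def}
The root may be a node of degree two inserted in an edge.

\section{From nets to surfaces}
\begin{Prop}\label{prop:net}
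Let $\Net$ be an admissible net and $H>0$. For all large $n$ there is a properly embedded $H$-surface in $\Nil$ which bounds a regular neighbourhood of a piecewise linear graph $G_n$ homeomorphic to $\Net$. The graphs $D_nG_n$ converge to $\Net$ on compact sets, together with their tangent directions. The group $\pi_1(\Nil\setminus G_n)$ is finitely generated. If $\Net$ has no straight end, then the surface lies in a vertical solid cylinder.
\end{Prop}

\begin{proof}
\emph{Step 1: Balanced configurations with errors.} Replace each bounded edge of length $\ell$ by a path of $\lfloor nH\ell/2\rfloor$ edges, and each end by an infinite path. We introduce parameters $\delta_v,\delta_e\in\g$ for the vertices and edges of this graph, and $\delta_s\in\R$ for each straight end $s$. Consider these equations for forces $F_e$:
\begin{enumerate}[(i)]
\item $\sum_{e\text{ leaves }v}p(F_e)+\sum_{e\text{ enters }v}p(-F_e)=\delta_v$ at each vertex $v$;
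\item the products of the elements $T(F_e)\exp\delta_e$ along the two sides of each bigon agree;
\item the first force of each straight end $s$ has vertical component $\delta_s$.
\end{enumerate}
We solve them one after another, moving away from the root. Inside a path, (i) determines the next force. At a node we select an outgoing edge which is not a straight end. The other outgoing edges receive the forces $(f,j/n)$, where $(f,j)$ is taken from $\Net$, with the modification (iii). Then (i) determines the force of the selected edge. At the first node of a bigon we do not prescribe the force of the first side, but use it to solve (ii).

For $\delta=0$ and large $n$ this is possible by Lemma~\ref{lem:limit}, (N4) and the implicit function theorem. The equations (ii) are then non-degenerate, and the rescaled solution converges to $\Net$. Fix such an $n$. There is $\delta_0>0$ such that, when all parameters have norm at most $\delta_0$, we obtain forces depending continuously on $\delta$ on the finite paths and on the first edge of each end.

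Along the rest of an end, errors might accumulate. There we solve (i) and then project the new force radially to the shell $\Lambda^{-1}\leq|F|\leq\Lambda$. We choose $\Lambda$ large, so that all forces for $\delta=0$ lie well inside the shell, and then $\delta_0$ small. The angle condition of Section~2 holds at the nodes by (N1). It holds at the other vertices because $(e^{4i\alpha}f,j)\neq-(f,j)$ for every unit vector $(f,j)$.

\emph{Step 2: A fixed point.} Cut each end after $m$ edges, and impose no equation at its last vertex. Given $\delta$ and vectors $|\sigma_e|\leq\eps^{1/4}$, apply Proposition~\ref{prop:glue} to the forces from Step~1. Define new parameters by
\begin{gather*}
\sigma_e'=\sigma_e-b_e,\qquad T(F_e)\exp\delta_e'=T_e,\qquad\delta_s'=j_{e(s)}-\Phi_{e(s)^-}(K_3),\\
\delta_v'=\sum_{e\text{ leaves }v}p(F_e)+\sum_{e\text{ enters }v}p(-F_e)-\sum_{h\text{ at }v}\Phi_h .
\end{gather*}
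Here $e(s)$ is the first edge of $s$, and in the second line $\Phi_h$ is restricted to right invariant fields. We have $\sigma'=O(\eps^{3/10})$ and $\delta'=O(\eps^{1/4})$, uniformly in $m$. For small $\eps$, Brouwer's theorem gives a fixed point.

At the fixed point, all $b_e$ vanish. By (ii) there are centres $c_v$ with $c_{v'}=c_vT_e$, and we place the root according to $D_n^{-1}\Net$. Each straight end starts with exactly zero vertical flux. The spherical part of $v$ has mean curvature $H$ whenever (i) holds at $v$.

\emph{Step 3: The ends.} We claim that the radial projection is never used. Suppose that (i) holds at all vertices of an end which precede the edge $e$. Then the end has mean curvature $H$ up to the neck of $e$. By \eqref{flux}, all these necks have the same flux for all four Killing fields. Let $\Pi,J,I$ belong to this flux divided by $2\pi\eps$. Apply Proposition~\ref{prop:glue} (b) with the origin at the centre of the tail sphere of $e$, and use \eqref{inv} and the transformation rules. This gives
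\begin{equation}\label{end}
|F_e|^2=I+o(1),\qquad j_e=J+o(1),\qquad f_e=\Pi+2iJw_e+o(1),
\end{equation}
where $w_e$ is the projection of the centre of the neck. The errors tend to zero with $\eps$, uniformly in $e$ and $m$. So $|F_e|$ is close to its value on the first edge. The next force given by (i) therefore lies in the shell, and the claim follows by induction.

Thus the surface has mean curvature $H$ except on the last sphere of each end. Keep $\eps$ fixed and let $m\to\infty$. The data and the functions $u$ are uniformly bounded, so a diagonal subsequence converges to a complete immersed $H$-surface. It satisfies all the estimates above.

\emph{Step 4: Embeddedness.} Let $G_n$ consist of the segments which join the centre of each sphere to the centres of its necks. Choose $\eps=\eps(n)$ so small that the following holds as $n\to\infty$. The graphs $D_nG_n$ converge to $\Net$, with their tangent directions, on bounded parts of the abstract graph. Along each path, the projected steps have length $2/H+o(1)$ and turn by $O(1/n)$. Moreover, by \eqref{step} and \eqref{end}:
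\begin{itemize}
\item Each helical end of $D_nG_n$ stays uniformly close to the cylinder containing the corresponding end of $\Net$. Its direction is uniformly close to the horizontal direction tangent to that cylinder. So its height, with the origin on the axis of the cylinder, is monotone at a rate bounded away from zero.
\item On each straight end $J=0$. So its projected direction is uniformly close to that of the corresponding end of $\Net$.
\end{itemize}
In particular the surface is proper, and its projection is bounded if there is no straight end.

We claim that, for large $n$, the balls of non-adjacent vertices are a uniform distance apart. Otherwise there are such pairs $u_n\neq v_n$ whose balls have distance tending to zero. If both stay in a bounded part of $\Net$, they converge to the same point of it, since $\Net$ is embedded. If one diverges along an end, then by (N2) and the two properties above, the other lies on the same end. On that end the height or a projected coordinate is monotone at a definite rate. In either case, $u_n$ and $v_n$ are joined by a path of $o(n)$ edges.

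This path has at least two edges. Up to $o(1)$, its projected direction is constant, apart from at most one corner at a node. Let $\gamma>\pi/3$ be the smallest angle in (N1). The projections of the two centres then have distance at least
\[
\tfrac2H\big(2\sin\tfrac\gamma2-o(1)\big),
\]
which exceeds $2/H$ by a fixed amount. As each ball projects to a disc of radius $1/H$, this is a contradiction.

Adjacent pieces are disjoint away from their neck by convexity, and near the neck Proposition~\ref{prop:glue} (d) applies. So the surface is embedded if $\eps(n)$ is small enough. It bounds a union of slightly deformed convex balls, joined along the discs spanning the waists. This is a regular neighbourhood of $G_n$.

Finally, far out the ends of $G_n$ lie in disjoint convex sets which miss the rest of the graph, and on each of them some affine function is strictly monotone. So they can be straightened by an isotopy. Hence $\pi_1(\Nil\setminus G_n)$ is finitely generated.
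\end{proof}

\section{Surfaces of every genus with at least two ends}
The handles come from a helical string which splits in two and then reunites.

\begin{Lem}\label{lem:bigon}
There is an admissible net which consists of one bigon and two helical ends, with the root on the lower end. When oriented upwards, the two ends have the same values of $|f|$ and $j$, and they lie on the same vertical cylinder.
\end{Lem}
\begin{proof}
Consider a string of length $\ell$ which starts at the origin with force $(f,j)$. Put $\vartheta=\arg f$ and $\psi=j\ell/|f|$. By \eqref{string} it ends at
\begin{equation}\label{endpoint}
w=\ell\,\frac{\sin\psi}\psi\,e^{i(\vartheta+\psi)},\qquad z=\ell^2\,\frac{2\psi-\sin2\psi}{4\psi^2}.
\end{equation}
For $\ell=\psi/|\sin\psi|$ we get $|w|=1$ and $z=Z(\psi):=(2\psi-\sin2\psi)/(4\sin^2\psi)$. Put $\psi_2=5\pi/4$. Then
\[
Z(3\pi/4)=\tfrac{3\pi}4+\tfrac12<\tfrac{5\pi}4-\tfrac12=Z(\psi_2),
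\]
and $Z(\psi)\to\infty$ as $\psi\to\pi$. So there is $\psi_1\in(3\pi/4,\pi)$ with $Z(\psi_1)=Z(\psi_2)=:z_1$. The two strings with lengths $\ell_a=\psi_a/|\sin\psi_a|$, $a=1,2$, and initial forces
\[
F_1=(e^{-i\psi_1},\ \sin\psi_1),\qquad F_2=(e^{-i\pi/4},\ \sin\tfrac\pi4)
\]
both run from $(0,0)$ to $(1,z_1)$. They arrive in the directions $e^{i\psi_1}$ and $e^{i\pi/4}$.

Let $(f,j)=F_1+F_2$. Attach an end which arrives at $(0,0)$ with force $(f,j)$, and one which leaves $(1,z_1)$ with force $(\bar f,j)$. Then both nodes are balanced. Since $\im f=-j$, we have $\bar f-2ij=f$, so the two ends project to the same circle. At each node the sides of the bigon make the angle $\psi_1-\pi/4\in(\pi/2,3\pi/4)$, and the end is opposite to their bisector. This gives (N1), and (N2) and (N3) are clear.

All circles involved pass through $w=0$, so $z$ increases strictly along every edge. Therefore only the two sides of the bigon could meet away from the nodes. Their circles have different radii and meet only at $0$ and $1$. The first side makes less than one turn, so it lies over these points only at its endpoints. Thus the net is embedded.

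It remains to check (N4). For fixed $\ell=\ell_a$, the curve $\psi\mapsto(|w|,z)$ given by \eqref{endpoint} is regular at $\psi_a$, because $\tan\psi_a\neq\psi_a$. Its slope there is $dz/d|w|=-\cot\psi_a$, and these two slopes differ. Suppose that variations $\dot F_1=-\dot F_2$ move both endpoints with the same velocity. Then $\dot\psi_1=\dot\psi_2=0$, and hence $\dot\vartheta_1=\dot\vartheta_2=:c$. So $\dot F_a=c\,(if_a,0)+t_aF_a$ with real $t_a$, and
\[
c\,(if,0)+t_1F_1+t_2F_2=0 .
\]
The linear form $(\tilde f,\tilde\jmath)\mapsto\im\tilde f+\tilde\jmath$ vanishes on $F_1$ and $F_2$. On $(if,0)$ it takes the value $\cos\psi_1+\cos\frac\pi4<0$. Thus $c=0$, and then $t_1=t_2=0$.
\end{proof}

\begin{Theorem}\label{thm:top}
For every $H>0$, $g\geq0$ and $k\geq2$ there is a connected, properly embedded $H$-surface in $\Nil$ with genus $g$ and $k$ ends. For $k=2$ it lies in a vertical solid cylinder.
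\end{Theorem}
\begin{proof}
Move the origin to the axis of the cylinder in Lemma~\ref{lem:bigon}. A screw motion about this axis carries the lower node, with its incoming force, to any given point of the upper end, with the force there. So we can join $g$ copies of the net in series. For $g=0$ we take a single complete helical string. The height is linear along the connecting edges and bounded on each bigon. If the connecting edges are long, we therefore get an admissible net with $g$ bigons and two ends.

Now choose $k-2$ points with distinct projections on the upper end, higher than all bigons. At each of them attach a straight end pointing radially outwards. These rays have constant height and meet the helix at right angles, and the enlarged graph is embedded. Give them forces of size $t>0$. Restore the balance at the new nodes, from the lowest upwards, by changing the force of the helical edge that follows. For small $t$ this moves any bounded part of the graph only slightly, and the upper end still rises on a nearby cylinder. So we obtain an admissible net with first Betti number $g$ and $k$ ends. Proposition~\ref{prop:net} gives the surface.
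\end{proof}

\section{Knotted surfaces}
For $R>1$ and $a\in\mathbb Z/4$ consider the four strings
\[
\gamma_a(s)=\big(i^a(R-e^{is}),\ s-R\sin s\big),\qquad|f|=1,\quad j=\tfrac12 .
\]
They project to four unit circles surrounding the origin. Each string rises by $2\pi$ per turn, but descends while it passes close to the $z$-axis. We show that this ties the four strings together at every turn. For a positive integer $m$ put
\[
B_m=\{|w|\leq R+2,\ \pi\leq z\leq(2m+1)\pi\}.
\]
Recall that a \emph{three-colouring} of a diagram assigns elements of $\mathbb F_3$ to its arcs, such that the three colours at each crossing add up to zero. By the Wirtinger presentation, a colouring defines a homomorphism from the fundamental group of the complement to $S_3=\mathbb F_3\rtimes\{\pm1\}$. It sends the meridian of an arc of colour $c$ to the reflection in $c$; see \cite{CF}.

\begin{Lem}\label{lem:colour}
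Let $R$ be close to $1$. The diagram of $B_m\cap\bigcup\gamma_a$, seen from the $z$-axis, has a space of three-colourings of dimension at least $m$.
\end{Lem}
\begin{proof}
We draw the diagram in the coordinates $(\phi,z)$, where $\phi=\arg w$. Along each string, $z'=1-R\cos s=|w|^2\phi'$. Define $s_0\in(0,\pi/2)$ by $\cos s_0=1/R$, and put $d=R\sin s_0-s_0>0$. The picture of $\gamma_a$ consists of graphs of slope $|w|^2$ over the interval $|\phi-a\pi/2|\leq\arcsin(1/R)$, joined at cusps. They are the \emph{inner arcs} $|s-2\pi l|\leq s_0$, on which $|w|^2\leq R^2-1$, and the \emph{outer arcs} between them, on which $|w|^2\geq R^2-1$. So inner arcs lie in front of outer arcs, and they have smaller slope.

Consider the rectangle $a\pi/2<\phi<(a+1)\pi/2$, $|z-2\pi l|<\pi$, and measure heights from $2\pi l$. Only $\gamma_a$ and $\gamma_{a+1}$ meet it. The string $\gamma_a$ enters at the lower left corner on an outer arc and rises to a cusp of height $d$ in the right half. It returns to the left side on an inner arc, at positive height. The picture of $\gamma_{a+1}$ is the reflection of this in the centre of the rectangle.

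As $R\to1$ we have $d\to0$, while the height at which the outer arc of $\gamma_a$ passes the vertical middle line tends to $1-\pi/2$. Choose $R$ so that this height is less than $-d$. Then the outer arc of $\gamma_a$ lies below all of $\gamma_{a+1}$ in the left half. By symmetry, the outer arc of $\gamma_{a+1}$ lies above all of $\gamma_a$ in the right half. The two inner arcs have heights of opposite signs. Comparing slopes, we find exactly two crossings in the rectangle: each outer arc passes once behind the inner arc of the other string.

Now choose any $c_1,\dots,c_m\in\mathbb F_3$. Give the colour $(-1)^ac_l$ to the $l$-th inner arc of $\gamma_a$, continued through both its cusps up to the next undercrossing. Give the colour $0$ to everything else. The colours at each crossing are then $c_l$, $-c_l$ and $0$, for some $l$.
\end{proof}

\begin{Theorem}\label{thm:knot}
For every $H>0$ there are infinitely many connected, properly embedded $H$-surfaces in $\Nil$ of genus zero with sixteen ends, no two of which are related by a homeomorphism of $\Nil$. In particular, no two of them are ambiently isotopic.
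\end{Theorem}
\begin{proof}
\emph{The net.} Fix $R$ as in Lemma~\ref{lem:colour} and a small $q>0$. Restrict the four strings to $-\pi\leq s\leq(2m+3)\pi$. Both endpoints of $\gamma_0$ lie over $w=R+1$, and the force there is $(i,\frac12)$. Attach two ends at each of them, with outgoing forces
\[
(-q,\tfrac12),\ (i+q,0)\quad\text{at the top},\qquad(-q,-\tfrac12),\ (-i+q,0)\quad\text{at the bottom}.
\]
Rotate these ends by $i^a$ for the other strings. Then join the origin to the four points $\gamma_a(0)$ by straight segments. The result is a tree with sixteen ends, and all its angles are at least $\pi/2$.

This tree is embedded. The helical ends of $\gamma_0$ project to circles of radius $q$ through $R+1$, so they miss the other three strings and their ends. With the origin moved over $R+1$, the height is strictly monotone along the line formed by $\gamma_0$ and its two helical ends, and constant on its two straight ends. Hence these five edges meet only at their nodes. The straight ends of $\gamma_0$ lie in $\re w\geq R+1$ and miss the other strings. The four upper straight ends project to different quadrants, and $z$ increases along them. The same holds for the lower ones, with $z$ decreasing. Finally, the four segments meet the cylinders over the circles only in the points $\gamma_a(0)$.

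Give the segments a small force of size $t>0$. Restore the balance at $\gamma_a(0)$ by changing the force on the part $s<0$, and then on the lower helical end. For small $t$ this gives an admissible net, rooted at the origin, which meets $B_m$ exactly in the four arcs of Lemma~\ref{lem:colour}.

\emph{The invariant.} Let $\Sigma_m$ and $G_n$ be given by Proposition~\ref{prop:net}, and put $G=D_nG_n$. We take $n$ so large that $G\cap B_m$ is isotopic in $B_m$ to these four arcs. One component of $\Nil\setminus\Sigma_m$ is simply connected. The other has the finitely generated fundamental group $\pi_m=\pi_1(\Nil\setminus G)$. So the number of homomorphisms $\pi_m\to S_3$ is finite, and it is invariant under homeomorphisms of $\Nil$.

The graph $G$ contains four disjoint proper lines, corresponding to the $\gamma_a$ with their helical ends. The linking number with their union, modulo two, is a character $\chi\colon\pi_m\to\{\pm1\}$. The lifts of $\chi$ to $S_3$ form a vector space over $\mathbb F_3$, the space of cocycles. On $\pi_1(B_m\setminus G)$ the corresponding space has dimension at least $m$, by Lemma~\ref{lem:colour}. The surface $\partial B_m\setminus G$ is a sphere with eight punctures, so its group is free of rank seven. Hence the cocycles which vanish on it form a space of dimension at least $m-7$. By van Kampen's theorem, each of them extends by zero outside $B_m$.

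So there are at least $3^{m-7}$ homomorphisms $\pi_m\to S_3$. Since $m$ is arbitrary, the invariant takes infinitely many values.
\end{proof}

\section{Twice punctured tori in \texorpdfstring{$\Sol$ and $\PSL$}{Sol and PSL(2,R)}}
These spaces have no dilations, so we take $H$ large and let chains follow Riemannian geodesics. We use the metric $e^{2z}dx^2+e^{-2z}dy^2+dz^2$ on $\Sol$. On the group $\PSL$ we use a left invariant metric with base curvature $\kappa$ and bundle curvature $\tau>0$, where $-12\tau^2<\kappa<0$. This includes the standard metric, $\kappa=-1$ and $\tau=\frac12$.

\begin{Theorem}\label{thm:sol}
In each of these spaces, and for all sufficiently large $H$, there is a properly embedded $H$-surface of genus one with two ends. It stays within bounded distance of a geodesic.
\end{Theorem}
\begin{proof}
\emph{A geodesic net.} There are orthogonal axes $\Gamma_1,\Gamma_2$ whose half-turns generate a group $\mathcal G$ of order four. In $\Sol$ we take the diagonals $x=y$ and $x=-y$ of the plane $z=0$. In $\PSL$ we take the fibre and a horizontal geodesic. The set of products $Y=\Gamma_2\Gamma_1$ is the plane $z=0$, respectively a vertical plane. Let $\gamma_\beta$ be the unit speed geodesic which leaves $1$ towards a fixed side of $Y$, orthogonally to $\Gamma_2$ and with $\langle\gamma_\beta'(0),\Gamma_1'(0)\rangle=\beta\in(0,1)$.

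In $\Sol$ we choose the side $z>0$. The geodesic satisfies
\[
x'=\beta e^{-2z}/\sqrt2,\qquad y'=\beta e^{2z}/\sqrt2,\qquad z'^2=1-\beta^2\cosh2z ,
\]
and we put $\beta_0=0$. In $\PSL$ it projects to a curve of curvature $2\tau\beta/\sqrt{1-\beta^2}$. This is a circle if $\beta>\beta_0:=\sqrt{-\kappa/(4\tau^2-\kappa)}$, and it is traversed in the sense in which horizontal lifts rise. In both spaces $\beta_0<\sqrt3/2$.

For $\beta>\beta_0$ the geodesic first returns to $Y$ at a time $\ell(\beta)$, transversally, and at a point $\Gamma_2(s)\Gamma_1(t)$ with $s\neq0$ and $t>0$. The function $\ell$ is analytic and tends to infinity as $\beta\to\beta_0$. Fix $\beta_*\in(\beta_0,\sqrt3/2)$ with $\ell'(\beta_*)\neq0$.

Translate the arc of $\gamma_{\beta_*}$ by $\Gamma_2(-s)$, attach the ray $\Gamma_1([t,\infty))$, and take the orbit under $\mathcal G$. We get a cycle of four arcs with two rays. This graph is embedded. In $\Sol$ the open arcs lie in different open quadrants of the coordinates $(x+y,z)$. In $\PSL$ they project to the four open halves of two externally tangent circles. The arcs join smoothly on $\Gamma_2$. On $\Gamma_1$ they meet each other at the angle $2\arccos\beta_*>\pi/3$, and they meet the rays at obtuse angles.

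\emph{Chains.} By (S4), as $H\to\infty$ the map $p$ tends to the identity in $C^1$ on the unit sphere, and $T(F)=\exp(\frac2H(F/|F|+o(1)))$. By \eqref{chain}, all forces of a chain have the same momentum $\mu$ on right invariant fields. Define a vector field $V$ by $\langle V,K\rangle=\mu(K)$ for all right invariant $K$. The centres of the chain follow a consistent scheme of step size $2/H$ for $V/|V|$. If $V(1)=\gamma_\beta'(0)$, then $\gamma_\beta$ is an integral curve of this field, since geodesics conserve momentum too. So the chain with $c_0=1$ and $p(F_0)=\gamma_\beta'(0)$ converges to $\gamma_\beta$.

Take $\lfloor H\ell(\beta_*)/2\rfloor$ steps and a short interval $[\beta_1,\beta_2]$ about $\beta_*$. For large $H$, the last centre lies on opposite sides of $Y$ for $\beta=\beta_1$ and $\beta=\beta_2$.

\emph{Gluing.} Replace the four arcs by paths with this number of edges, and the rays by infinite paths. Orient all edges away from the two vertices on $\Gamma_2$. We repeat Steps~1--3 of Proposition~\ref{prop:net} with $\mathcal G$-invariant parameters $\sigma_e,\delta_v$ and the additional parameter $\beta\in[\beta_1,\beta_2]$.

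At a vertex on $\Gamma_2$, the vector $\delta_v$ is parallel to $\Gamma_2'$, and we solve (i) by $p(F_0)=\gamma_\beta'(0)+\delta_v/2$. All later forces follow from (i). On the rays they are parallel to $\Gamma_1'$ and point outwards, and there we use the radial projection.

Equation (ii) is replaced as follows. Let $d$ be the signed distance from $Y$ of the product of the $T_e$ along one of the four paths. Define $\beta'$ as the point of $[\beta_1,\beta_2]$ nearest to $\beta\pm d$, with the sign that moves both endpoints inwards. At a fixed point $d=0$, so the product has the form $\Gamma_2(s)\Gamma_1(t)$. We put the first sphere of the path at $\Gamma_2(-s)$. Its last sphere then lies on $\Gamma_1$, and the cycle closes by symmetry.

Along a ray, the flux of the right invariant field tangent to $\Gamma_1$ is constant, and its size is $2\pi\eps(|F_e|+o(1))$. So the radial projection is never used, and we obtain a complete $H$-surface as in Step~3.

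Let $H\to\infty$, with $\eps=\eps(H)$ small enough. Then $\beta\to\beta_*$, and the centres converge to the geodesic net. Along the rays they lie exactly on $\Gamma_1$. The spheres are almost round, and all angles of the net exceed $\pi/3$. So the argument of Step~4, with distances in $X$ in place of projected distances, shows that the surface is properly embedded.
\end{proof}

\section{Possible generalisations and open problems}
\subsection{Compact surfaces}
We do not decide whether compact embedded $H$-surfaces in $\Nil$ must be spheres. Stable ones are spheres \cite{EM}, while hemispheres of Berger spheres can contain embedded tori \cite{LM}. Nets cannot give a counterexample. By \eqref{string}, the function $\re(\bar wf)+2jz$ has derivative $|f|>0$ along a string, and its boundary values cancel at a balanced node. So no net is compact.

\subsection{Unduloids with large necks}
Theorem~\ref{thm:und} only gives unduloids with small necks. It would be interesting to know whether they belong to a connected family which ends at the cylinders of \cite{Vrz}, as happens in $\mathbb H^2\times\R$ \cite{MT20}.

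\subsection{Fewer ends and smaller mean curvature}
The number sixteen in Theorem~\ref{thm:knot} is unlikely to be optimal, and one may ask whether an embedded $H$-annulus in $\Nil$ can be knotted. We also leave open whether Theorem~\ref{thm:sol} holds for all $H>H(X)$.

\end{document}
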